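\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fr}{\mathbin{*_{\mathrm r}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
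\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=3pt}

\title[Classification of simple reduced free products]{Classification of simple reduced free products\\ of nuclear $\mathrm C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a reduced free product of finitely or countably many separable unital $\mathrm C^*$-algebras with faithful traces, at least two of them nonscalar. It is proved that the product is simple exactly when the atoms of the traces satisfy an explicit inequality, and that it then freely absorbs the $\mathrm C^*$-algebra $D$ of an infinite semicircular family. Consequently, all simple products of this kind with nuclear UCT factors are classified by the Elliott invariant, without stabilization and without Haar unitaries. The corresponding statement for nonsimple products is shown to be false.
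\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In \cite{ELN}, Elliott, Li and Niu classify tracial reduced free products of nuclear UCT $\mathrm C^*$-algebras by the Elliott invariant, once an auxiliary free factor $D$ has been adjoined. Their work extends the isomorphism theorem of Hirshberg and Phillips \cite{HP}, and they report an independent proof by White and collaborators. The auxiliary factor can be omitted for products which absorb it. We determine exactly which products these are, and obtain a classification of all simple products.

The question of when a reduced free product is simple goes back to Powers \cite{Powers}. Avitzour \cite{Avitzour} gave a sufficient condition in terms of orthogonal unitaries, under which Dykema, Haagerup and R\o rdam \cite{DHR} proved stable rank one. Necessary and sufficient conditions were found by Dykema \cite{DykemaSimple} for finite-dimensional commutative factors and by Ivanov \cite{Ivanov} for all finite-dimensional factors. Robert's selflessness \cite{Robert}, which implies strict comparison, has been established for free products under rapid decay hypotheses \cite{HKR}, under Avitzour's condition \cite{FKOP}, and when one factor has a Haar unitary \cite[Corollary~E]{KP}.

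Free absorption by finite products is due to Shlyakhtenko \cite[Theorem~5.2]{Shl}, who built on OpenAI's isomorphism of the free group factors \cite{OpenAI}. His theorem requires a Haar unitary in each of two factors. In \cite[Section~12.3]{ELN} it is applied to grouped factors and inside corners. This covers the simple products of finite-dimensional algebras, and simple products in which one factor has a nontrivial projection and another has three nonzero orthogonal projections. Each of these arguments needs special unitaries or projections in the factors.

In this paper, a \emph{family} $\mathcal A=(A_i)_i$ is a finite or countable collection of separable unital $\mathrm C^*$-algebras, each with a selected faithful tracial state, and $P_{\mathcal A}$ is its reduced free product. The family is \emph{proper} if at least two members differ from $\C$. We write
\[
 D=\mathrm C^*(S_1,S_2,\dots)
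\]
for the algebra of a standard free semicircular family. Equivalently, $D$ is the infinite reduced free power of $\mathrm C([0,1])$ with Lebesgue measure. For a factor $A$, let $\mathrm M_{n_j}$ be the matrix direct summands of its tracial von Neumann closure $A''$, and let $\alpha_j$ be the trace of the unit of the $j$th summand. Put
\[
 \nu(A)=\max_j\ \alpha_j/n_j^2,
\]
with $\nu(A)=0$ if there are no such summands. For a commutative algebra, this is the mass of the largest atom.

\begin{introtheorem}[Classification of simple products]\label{thm:class}
Let $\mathcal A$ and $\mathcal B$ be proper families of nuclear UCT algebras such that $P_{\mathcal A}$ and $P_{\mathcal B}$ are simple. Then
\[
 P_{\mathcal A}\cong P_{\mathcal B}\quad\Longleftrightarrow\quad\Ell(P_{\mathcal A})\cong\Ell(P_{\mathcal B}).
\]
Each isomorphism of Elliott invariants lifts to a $^*$-isomorphism, and each unital morphism of Elliott invariants lifts to a unital embedding.
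\end{introtheorem}

Every $D$-stabilized product considered in \cite{ELN} is the simple product of a proper family, so Theorem~\ref{thm:class} contains the classification proved there. We deduce it from that classification and the following result, in which the factors are arbitrary.

\begin{introtheorem}[Simplicity and absorption]\label{thm:absorb}
For a proper family $\mathcal A=(A_i)_i$, the following are equivalent.
\begin{enumerate}
\item $\sum_i(1-\nu(A_i))>1$.
\item $P_{\mathcal A}$ is simple.
\item $P_{\mathcal A}$ has no finite-dimensional representation.
\item There is a trace-preserving isomorphism $P_{\mathcal A}\to P_{\mathcal A}\fr D$.
\end{enumerate}
If these hold and the factors are grouped as $P_{\mathcal A}=A\fr B$ with $A,B\ne\C$, then the isomorphism can be chosen to fix $B$ pointwise and to conjugate $A$ by a unitary arbitrarily close to $1$.
\end{introtheorem}

For finite families of finite-dimensional algebras, this is the combination of \cite{Ivanov} and \cite[Section~12.3]{ELN}. In general, the equivalence of (i) and (ii) also appears to be new, as does the next consequence.

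\begin{introcorollary}[Regularity]\label{cor:regular}
If the product of a proper family is simple, then it is selfless. In particular, it has a unique tracial state, stable rank one and strict comparison.
\end{introcorollary}

It is natural to ask whether Theorem~\ref{thm:class} holds for all products, simple or not. It does not.

\begin{introtheorem}[Nonsimple products]\label{thm:counter}
There are infinitely many pairwise nonisomorphic products, each of two nonscalar type~I algebras, with isomorphic Elliott invariants.
\end{introtheorem}

Remark~\ref{rem:scope} discusses the other hypotheses of Theorem~\ref{thm:class}.

The absorption argument uses the rotation flow of \cite[Section~2]{Shl}. That flow comes from a derivation $\delta$ which is small on the generators. If its conjugate variable $g$ satisfies $\delta(g)\approx1\otimes1$, the flow rotates a new semicircular element into the old algebra. In \cite{OpenAI,Shl} the derivation is obtained from a cocycle on a free group, and no such group is available here.

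We use instead a normalized sum of long random words and the adjoint of its liberation derivative. We do not try to make $\delta(g)$ close to $1\otimes1$. We show that, after compression to a hereditary subalgebra whose support has trace $t$, the rotation has error $O(t^{3/2})$. A semicircular element can be assembled from a matrix of size $O(1/t)$ with entries in such subalgebras. Rotating these entries one at a time leaves a total error $O(t^{1/2})$. The passage from a corner to the whole algebra by fullness is suggested by \cite[Section~12.3]{ELN}, but here no projection of the $\mathrm C^*$-algebra is used.

Section~\ref{sec:prelim} sets up the calculus of words, and Section~\ref{sec:words} contains the estimates for random words. Absorption is proved in Section~\ref{sec:absorb} and the simplicity criterion in Section~\ref{sec:simple}. Section~\ref{sec:class} gives the classification and its limits, and Section~\ref{sec:examples} gives examples.

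\section{Preliminaries}\label{sec:prelim}

All selected traces are denoted by $\tau$, and representations are unital. The free-product trace is faithful \cite{DykemaFaithful}. For a faithful trace, $\|x\|=\lim_n\tau((x^*x)^n)^{1/2n}$. Hence a trace-preserving $^*$-homomorphism defined on a dense $^*$-subalgebra is isometric. We write $x^\circ=x-\tau(x)1$. The letter $C$ denotes constants which may change from line to line.

\subsection{Words}
In each factor, fix a dense unital $^*$-subalgebra of countable dimension. The Gram--Schmidt process gives it an orthonormal linear basis consisting of $1$ and further self-adjoint elements, which we call \emph{letters}. A \emph{word} is a product of letters in which neighbours come from different factors. The words, including the empty word $1$, form an orthonormal basis of $L^2$ of the free product. The adjoint of a word is its reversal.

We write $|w|$ for the length of $w$, and $w_j$, $w_{\le j}$, $w_{>j}$ for its $j$th letter and the corresponding segments. The length of a linear combination of words is the largest length which occurs.

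Unless a family is specified, $P=A\fr B$ with $A,B\neq\C$. The chosen dense subalgebras are $A_0,B_0$, and $P_0$ is the span of the words. For words $u,v$, repeated centring gives
\begin{equation}\label{eq:product}
 u^*v=\sum_{k\ge0:\ u_{\le k}=v_{\le k}}\omega_k(u,v),
\end{equation}
where $k\le\min\{|u|,|v|\}$. Here
\[
 \omega_k(u,v)=(u_{>k+1})^*(u_{k+1}v_{k+1})^\circ\,v_{>k+1}
\]
if $u_{k+1}$ and $v_{k+1}$ exist and belong to the same factor, and $\omega_k(u,v)=(u_{>k})^*v_{>k}$ otherwise. In particular, products of a bounded number of words in a fixed finite set of letters involve only a fixed finite set of letters.

\subsection{Tensors}
In the minimal tensor product $P\otimes P^{\op}$ we use the notation
\[
 (x\otimes y)(x'\otimes y')=xx'\otimes y'y,\qquad
 (x\otimes y)\#z=xzy,\qquad (x\otimes y)^\dagger=y^*\otimes x^*.
\]
The map $\dagger$ is a conjugate-linear $^*$-automorphism, and $(\zeta\#z)^*=\zeta^\dagger\#z^*$. The outer bimodule structure is $x\cdot\zeta\cdot y=(x\otimes y)\zeta$.

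The next estimate is a form of Haagerup's inequality \cite{Haagerup}; see Ricard and Xu \cite{RX} for free products.

\begin{lemma}\label{lem:RD}
For each finite set of letters there is a constant $C$ with the following property. If $x\in P$ and $\zeta\in P\otimes P^{\op}$ involve only words of length at most $d$ in these letters, then
\[
 \|x\|\le C(d+1)^{3/2}\|x\|_2,\qquad \|\zeta\|\le C(d+1)^3\|\zeta\|_2 .
\]
\end{lemma}
\begin{proof}
Let $\ell(u)$ prefix $u$ to a word when the result is a word, and give zero otherwise. For a letter $c$, let $d_c$ be the compression of $c$ to the span of the words beginning in the factor of $c$. By \eqref{eq:product}, left multiplication by $w$ is the sum of the operators $\ell(u)\ell(v^*)^*$ with $w=uv$ and the operators $\ell(u)d_c\ell(v^*)^*$ with $w=ucv$.

Let $x_w$ be operator coefficients, and fix $|u|$, $|v|$ and, in the second case, $c$. The corresponding part of $\sum w\otimes x_w$ is the product of a row contraction, the matrix $(x_w)_{u,v}$ or $(d_c\otimes x_w)_{u,v}$, and a column contraction. Summing over these finitely many parts gives
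\[
 \Big\|\sum_{|w|\le d}w\otimes x_w\Big\|\le C(d+1)^{3/2}\Big(\sum_w\|x_w\|^2\Big)^{1/2}.
\]
Scalar coefficients give the first inequality. A further application gives the second.
\end{proof}

\begin{lemma}[{\cite[Lemma~2.3]{Shl}}]\label{lem:gauss}
Let $S$ be a standard semicircular element free from $P$. The map $\zeta\mapsto\zeta\#S$ extends continuously to $P\otimes P^{\op}$. If $p\in P''$ is a projection, possibly $1$, and $\zeta=(p\otimes p)\zeta$, then
\[
 \|\zeta\#S\|\le2\,\tau(p)^{1/2}\|\zeta\|.
\]
\end{lemma}
\begin{proof}
Write $S=\ell+\ell^*$ with $\ell^*x\ell=\tau(x)$ for $x\in P$. For algebraic $\zeta$,
\[
 \|\zeta\#\ell\|^2=\|(\tau\otimes\id)(\zeta\zeta^*)\|,\qquad
 \|\zeta\#\ell^*\|^2=\|(\id\otimes\tau)(\zeta\zeta^*)\|.
\]
These identities pass to the norm closure. Now use $\zeta\zeta^*\le\|\zeta\|^2\,p\otimes p$.
\end{proof}

Let $\partial:P_0\to P_0\odot P_0^{\op}$ be Voiculescu's liberation derivation \cite{VoiLib}, determined by
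\[
 \partial x=x\otimes1-1\otimes x\quad(x\in A_0),\qquad \partial|_{B_0}=0.
\]
Then $(\partial x)^\dagger=-\partial(x^*)$. For a word $w$, the tensor $\partial w$ is a sum of the tensors $w_{\le j}\otimes w_{>j}$ with coefficients $0$ or $\pm1$. Thus distinct words have orthogonal derivatives. If $w$ has length $n$ and begins and ends in $A$, then
\begin{equation}\label{eq:dw}
 \partial w=\sum_{j=0}^n(-1)^{j+1}w_{\le j}\otimes w_{>j}.
\end{equation}
Consequently, if $s=s^*$ is a combination of such words, then
\begin{equation}\label{eq:number}
 (\tau\otimes\tau)\big(\partial x\,(\partial s)^*\big)=(n+1)\,\tau(xs)\qquad(x\in P_0).
\end{equation}

\section{Random words}\label{sec:words}

Throughout this section $\dim B\ge3$. Fix a letter $a\in A$ and two distinct letters $b_0,b_1\in B$. A \emph{random word} has a prescribed length and begins in a prescribed factor. Its $A$-letters all equal $a$, and its $B$-letters are chosen independently and uniformly from $\{b_0,b_1\}$. A random word of length $j$ has at least $2^{(j-1)/2}$ equally likely values, and its adjoint is again a random word. Expectation is denoted by $\E$.

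\subsection{The limiting covariance}

\begin{lemma}\label{lem:shift}
Let $q$ be a nonempty word, and let $v$ be a random word of length $j$ such that $qv$ is a word. Then
\[
 \|\E\,v^*qv\|\le C(j+|q|)^3\,2^{-j/4},
\]
where $C$ depends only on the set of letters of $q$.
\end{lemma}
\begin{proof}
Expand $v^*(qv)$ by \eqref{eq:product} and fix $k$. Since $q$ is nonempty, the equation $v_{\le k}=(qv)_{\le k}$ determines $v_{\le k}$ letter by letter. The element $\omega_k(v,qv)$ has bounded $2$-norm and is a combination of words beginning with $(v_{>k+1})^*$. So two solutions $v$ give orthogonal elements unless they differ only in position $k+1$. The expectation of the $k$th term therefore has $2$-norm at most $C2^{-j/4}$. Sum over $0\le k\le j$ and apply Lemma~\ref{lem:RD}.
\end{proof}

Let $u$ be a random word of length $j$ beginning in $A$. By \eqref{eq:product},
\[
 \E\,uu^*=1+\sum_{k=1}^j\lambda_k^A,\qquad
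 \lambda_k^A=\E\,u_{\le k-1}(u_k^2)^\circ(u_{\le k-1})^*.
\]
The element $\lambda^A_k$ is a combination of words of length $2k-1$ which begin and end in $A$, with letters in a fixed finite set. Lemma~\ref{lem:shift} gives $\|\lambda^A_k\|\le Ck^32^{-k/4}$. Hence $\E\,uu^*$ converges in norm to
\begin{equation}\label{eq:Lambda}
 \Lambda=\Lambda_A=1+\sum_{k\ge1}\lambda^A_k,\qquad \Lambda\ge0,\quad\tau(\Lambda)=1.
\end{equation}
Words beginning in $B$ give $\lambda_k^B$ and $\Lambda_B$ in the same way, and
$\Lambda_B=\frac12(b_0\Lambda b_0+b_1\Lambda b_1)$. In particular, $\E\,uu^*$ is bounded uniformly over all random words $u$.

\begin{lemma}\label{lem:average}
Let $h\in P$, and let $u$ be a random word of length $j$ beginning in $A$. Then $\E\,u^*hu$ converges in norm to $\tau(\Lambda h)\Lambda_A$ along odd $j$, and to $\tau(\Lambda h)\Lambda_B$ along even $j$.
\end{lemma}
\begin{proof}
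The completely positive maps $h\mapsto\E\,u^*hu$ are uniformly bounded, so we may take $h\in P_0$. Fix $p$ larger than the length of $h$, write $u=u'v$ with $|u'|=p$, and put $h'=\E\,u'^*hu'$. Then $\tau(h')=\tau(\Lambda h)$, since $\lambda_k^A\perp h^*$ for $k>p$.

By \eqref{eq:product}, every word in $hu'$ ends with the last letter of $u'$. Every nonempty word $q$ in $u'^*hu'$ therefore begins or ends in the factor of that letter, so $qv$ or $q^*v$ is a word. Lemma~\ref{lem:shift} gives
\[
 \E\,u^*hu=\E\,v^*h'v=\tau(h')\,\E\,v^*v+o(1).
\]
Apply \eqref{eq:Lambda}, or its analogue for $B$, to $v^*$.
\end{proof}

\subsection{Derivatives of long words}

The following proposition is the main estimate. The splitting in Step~2 of its proof is of the kind used by Powers \cite{Powers} and, for selflessness, by Ozawa \cite{Ozawa}.

\begin{proposition}\label{prop:main}
There is a constant $C$ with the following property. Let $y\in P_0$ and $K=y\otimes y^*$. For all large odd $n$ there is a self-adjoint combination $s_n$ of words of length $n$, beginning and ending in $A$, such that $T_n=(n+1)^{-1/2}\partial s_n$ satisfies
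\begin{gather}
 \|s_n\|\le C,\qquad \|T_n\|\le C,\label{eq:bounded}\\
 \limsup_n\big\|K(T_nT_n^*-\Lambda\otimes\Lambda)K^*\big\|\le C\|y\|^2\,\tau(y^*y).\label{eq:compress}
\end{gather}
\end{proposition}
\begin{proof}
Put $r=\lfloor n^{1/4}\rfloor$, $m=\lceil2^{r/10}\rceil$ and $M=2m$. Call a quantity \emph{negligible} if its norm is $O(n^c2^{-\epsilon r})$ for some $c,\epsilon>0$; the implied constant may depend on $y$. For a word $w$ of length $n$, put
\[
 Y_j(w)=w_{\le j}\otimes w_{>j},\qquad
 \Delta(w)=\sum_{j=3r}^{n-3r}(-1)^{j+1}Y_j(w).
\]
Below, $h$ denotes either $1$ or $y^*y$, and $H=h\otimes h$. In the second case $H=K^*K$.

\smallskip
\emph{Step 1: choice of the words.}
Take independent random words $w^1,\dots,w^m$ of length $n$ beginning in $A$, and put $w^{m+\mu}=(w^\mu)^*$. With probability tending to one, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $\mu\ne\mu'$, the words $w^\mu$ and $w^{\mu'}$ have no common subword of length $r$.
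\item For $Y\in\{\Delta,Y_0,\dots,Y_n\}$, the averages of $YY^*$ and $Y^*HY$ over $w^1,\dots,w^M$ differ negligibly from their expectations.
\end{enumerate}
For (a), consider two specified subwords of length $r$. If they lie in independent words, they agree with probability at most $2^{-(r-1)/2}$. If they lie in a word and its reversal, agreement is either impossible or forces equality in at least $(r-3)/4$ disjoint pairs of $B$-positions. So (a) fails with probability at most $M^2n^22^{1-r/4}$, which tends to zero.

For (b), Lemma~\ref{lem:RD} shows that each tensor in question has norm $O(n^c)$. An average over $m$ independent samples thus has mean square deviation $O(n^{2c}/m)$ in $2$-norm. By Chebyshev's inequality, with probability tending to one all $O(n)$ deviations are at most $m^{-1/4}$ in $2$-norm. The tensors involve words of length $O(n)$ in a fixed finite set of letters, so Lemma~\ref{lem:RD} gives (b).

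Fix words satisfying (a) and (b), and put
\[
 s_n=M^{-1/2}\sum_{\mu=1}^Mw^\mu .
\]

\smallskip
\emph{Step 2: a splitting.}
Represent $P\otimes P^{\op}$ on $L^2(P)\otimes L^2(P)$. In the first tensor factor, let $E_\mu$ be the projection onto the span of the words beginning with $w^\mu_{\le2r}$. Let $F_\mu$ be the projection onto the span of the words whose first $r$ letters form a subword of $(w^\mu)^*$. By (a), the $E_\mu$ are mutually orthogonal, and so are the $F_\mu$. Moreover, for large $n$,
\begin{equation}\label{eq:EHE}
 E_{\mu'}HE_{\mu}=0\qquad(\mu\ne\mu').
\end{equation}
Indeed, suppose $h$ has length $d\le r/2$ and the word $v$ begins with $w^\mu_{\le2r}$. Every word in $hv$ has the form $v'v_{>d}$ with $|v'|\le2d$. Its first $2r$ letters therefore contain a subword of $w^\mu$ of length $r$, and (a) applies.

Let $Y$ be $\Delta$, or $Y_j$ with $j\ge3r$, and write $Y^\mu=Y(w^\mu)$. If $j\ge3r$ and a word $v$ is not in the range of $F_\mu$, then only terms with $k<r$ occur in the expansion \eqref{eq:product} of $w^\mu_{\le j}v$. All the resulting words begin with $w^\mu_{\le j-r}$. Thus
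\[
 R_\mu:=(1-E_\mu)Y^\mu\quad\text{satisfies}\quad R_\mu=R_\mu F_\mu .
\]
Write $M^{-1/2}\sum_\mu Y^\mu=L+R$, where
\[
 L=M^{-1/2}\sum_\mu E_\mu Y^\mu,\qquad R=M^{-1/2}\sum_\mu R_\mu.
\]
Orthogonality of the $F_\mu$ and \eqref{eq:EHE} give
\[
 RR^*=\frac1M\sum_\mu(1-E_\mu)Y^\mu Y^{\mu*}(1-E_\mu),\qquad
 L^*HL=\frac1M\sum_\mu(Y^\mu-R_\mu)^*H(Y^\mu-R_\mu).
\]
On expanding, every term other than $Y^\mu Y^{\mu*}$ or $Y^{\mu*}HY^\mu$ has $E_\mu$ or $F_\mu$ at one end. For any operators $Z_\mu$ we have $\|M^{-1}\sum E_\mu Z_\mu\|\le M^{-1/2}\max\|Z_\mu\|$, and likewise for the $F_\mu$. Together with (b), this shows that
\begin{equation}\label{eq:LR}
 RR^*-\E\,YY^*\quad\text{and}\quad L^*HL-\E\,Y^*HY\quad\text{are negligible.}
\end{equation}

\smallskip
\emph{Step 3: the expectations.}
For $j\le j'$, write the random word as $w=uzv$ with $|u|=j$ and $|uz|=j'$. The three parts are independent, and both $u$ and $v^*$ begin in $A$ when nonempty. We have
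\begin{equation}\label{eq:YY}
 \begin{aligned}
 Y_jY_{j'}^*&=uz^*u^*\otimes v^*zv,\\
 Y_j^*HY_{j'}&=(u^*hu\otimes1)(z\otimes z^*)(1\otimes vhv^*).
 \end{aligned}
\end{equation}
Suppose $3r\le j\le j'\le n-3r$. If $j=j'$, the first expression has expectation $\Lambda\otimes\Lambda+o(1)$, uniformly in $j$. If $j<j'$, its expectation is negligible: average first over $v$, and use Lemma~\ref{lem:shift} with $q=z$. Hence
\begin{equation}\label{eq:row}
 (n+1)^{-1}\E\,\Delta\Delta^*\longrightarrow\Lambda\otimes\Lambda .
\end{equation}
By Lemma~\ref{lem:average}, the expectations of $u^*hu$ and $vhv^*$ have norm at most $C\tau(h)+o(1)$. By Lemma~\ref{lem:RD},
\[
 \|\E\,z\otimes z^*\|\le C(|z|+1)^32^{-|z|/4},
\]
which is summable in $|z|=j'-j$. Therefore
\begin{equation}\label{eq:column}
 \limsup_n\ (n+1)^{-1}\|\E\,\Delta^*H\Delta\|\le C\tau(h)^2,
\end{equation}
with $C$ independent of $y$.

\smallskip
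\emph{Step 4: conclusion.}
Put $\Sigma_j=M^{-1/2}\sum_\mu Y_j(w^\mu)$. Taking $j=j'$ and $h=1$ in \eqref{eq:YY} shows that $\E\,Y_jY_j^*$ and $\E\,Y_j^*Y_j$ are uniformly bounded. So \eqref{eq:LR} gives $\|\Sigma_j\|\le C$ for $j\ge3r$. Since $\Sigma_j^\dagger=\Sigma_{n-j}$, the bound holds for all $j$. In particular, $\|s_n\|=\|\Sigma_n\|\le C$.

Now let $L,R$ correspond to $Y=\Delta$, and divide both by $(n+1)^{1/2}$. Only $6r=o(n^{1/2})$ terms of \eqref{eq:dw} are omitted in $\Delta$, so $T_n=L+R+o(1)$. By \eqref{eq:LR}, \eqref{eq:row} and \eqref{eq:column},
\[
 \|L\|,\|R\|\le C,\qquad RR^*\to\Lambda\otimes\Lambda,\qquad \limsup_n\|KL\|\le C\tau(y^*y).
\]
This proves \eqref{eq:bounded}. Finally,
\[
 K\big((L+R)(L+R)^*-RR^*\big)K^*=(KL)(L+R)^*K^*+KR(KL)^*,
\]
and $\|K\|=\|y\|^2$. This proves \eqref{eq:compress}.
\end{proof}

\section{Absorption of the semicircular algebra}\label{sec:absorb}

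We continue to assume that $\dim B\ge3$. Consider the free product of $P$ with some semicircular elements. Call a trace-preserving automorphism of it \emph{$\eta$-small} if it fixes $B$ pointwise and acts on $A$ as $\Ad(U)$ for a unitary $U$ with $\|U-1\|\le\eta$. The inverse of an $\eta$-small automorphism is $\eta$-small, and the constants add under composition. For each $x\in P$, the displacement of $x$ under $\eta$-small automorphisms tends uniformly to zero with $\eta$.

\subsection{The rotation flow}

The next lemma is a variant of \cite[Lemma~2.2]{Shl}, which rests on Voiculescu's exponentiation of trace-preserving derivations \cite{VoiCyc}. We include a proof because $A_0$ need not be finitely generated.

\begin{lemma}\label{lem:flow}
Let $\xi\in P_0\odot P_0^{\op}$ satisfy $\xi^\dagger=-\xi$, and put $\delta x=(\partial x)\xi$. There is $g=g^*\in P_0$ with
\[
 \tau(xg)=(\tau\otimes\tau)(\delta x)\qquad(x\in P_0).
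\]
Let $Q=P\fr\mathrm C^*(S)$, let $Q_0$ be the algebra generated by $P_0$ and $S$, and let $V$ be the derivation of $Q_0$ with
\[
 Vx=\delta x\,\#\,S\quad(x\in P_0),\qquad VS=-g.
\]
There are $2|t|\|\xi\|$-small automorphisms $\alpha_t$ of $Q$, for real $t$, with $\alpha_0=\id$ and $\frac d{dt}\alpha_t(F)=\alpha_t(VF)$ for $F\in Q_0$.
\end{lemma}
\begin{proof}
The functional $(\tau\otimes\tau)\circ\delta$ vanishes on all but finitely many words, so $g$ exists. It is self-adjoint because $(\delta x)^\dagger=\delta(x^*)$.

We first show that $\tau\circ V=0$. Extend $\delta$ to $Q_0$ by $\delta S=0$, and let $\partial_S$ be the derivation with $\partial_SS=1\otimes1$ and $\partial_S|_{P_0}=0$. For $G\in Q_0$,
\begin{equation}\label{eq:SD}
 \tau(SG)=(\tau\otimes\tau)(\partial_SG),\qquad \tau(gG)=(\tau\otimes\tau)(\delta G).
\end{equation}
The first identity is the Schwinger--Dyson equation. The second holds on $P_0$ by definition. By freeness, both of its sides vanish on an alternating centred product which involves a polynomial in $S$.

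Let $F=x_0Sx_1\cdots Sx_k$ with $x_i\in P_0$. Then $VF$ is the sum of the terms with one $x_i$ replaced by $\delta x_i\#S$, minus the sum of the terms with one $S$ replaced by $g$. Apply \eqref{eq:SD} at the new $S$ in the first sum and at $g$ in the second. Each becomes a sum over the pairs consisting of an index $i$ and an original occurrence of $S$. In both, the summand is the product of the traces of the two arcs into which the cyclic word is cut by that occurrence and by the tensor sign in $\delta x_i$. Thus $\tau(VF)=0$.

Put $X=\xi\#S=-X^*$, so that $Vx=xX-Xx$ on $A_0$ and $V=0$ on $B_0$. For $U\in Q$ and $Z=Z^*\in Q$, define $X(U,Z)$ and $g(U)$ by replacing each $A$-letter $c$ by $U^*cU$, and $S$ by $Z$. These are skew-adjoint and self-adjoint, respectively. Solve the polynomial system
\[
 U'=UX(U,Z),\qquad Z'=-g(U),\qquad U(0)=1,\quad Z(0)=S.
\]
The product $UU^*$ is constant, so $U$ is unitary because $Q$ is finite. Then $Z$ grows at most linearly. Hence the solution is global, and it is real analytic.

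The same substitution defines $^*$-homomorphisms $\alpha_t:Q_0\to Q$. They satisfy the asserted differential equation on generators, and so on $Q_0$. The analytic function $t\mapsto\tau(\alpha_tF)$ has derivatives $\tau(V^kF)=0$ at zero for $k\geq1$. So $\alpha_t$ preserves the trace and extends isometrically to $Q$. The analytic functions $t'\mapsto\alpha_t\alpha_{t'}F$ and $t'\mapsto\alpha_{t+t'}F$ have the same derivatives at zero. Hence $(\alpha_t)$ is a group of automorphisms. Finally, $\|U'\|=\|X\|\le2\|\xi\|$ by Lemma~\ref{lem:gauss}.
\end{proof}

\subsection{Rotation in a small hereditary subalgebra}

Let $P_\Lambda$ be the hereditary subalgebra of $P$ generated by $(\Lambda-\frac12)_+$. It is nonzero, since $\tau(\Lambda)=1$.

\begin{proposition}\label{prop:corner}
There is a constant $C$ with the following property. Let $k,k'\in P_\Lambda$ be nonzero positive contractions with $kk'=k'$, and let $p\in P''$ be the support of $k$. For every $\eta>0$ there is an $\eta$-small automorphism $\alpha$ of $P\fr\mathrm C^*(S)$ such that
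\[
 \dist\big(k'\alpha(S)k',\,P\big)\le C\tau(p)^{3/2}.
\]
\end{proposition}
\begin{proof}
Put $f(t)=\max\{t,\frac12\}^{-1/2}$ and $y_0=kf(\Lambda)$. Then
\[
 y_0\Lambda y_0^*=k^2,\qquad\|y_0\|^2\le2,\qquad\tau(y_0^*y_0)\le2\tau(p).
\]
Put $\varepsilon=\tau(p)^{3/2}$ and choose $y\in P_0$ with $\|y-y_0\|<\varepsilon$. Take $K,s_n,T_n$ from Proposition~\ref{prop:main}, and set
\[
 \xi_n=(n+1)^{-1/2}T_n^*K^*,\qquad z_n=ys_ny^*.
\]
We have $\xi_n^\dagger=-\xi_n$ and $\|\xi_n\|\to0$. Let $g_n$, $V$ and $\alpha_t$ be given by Lemma~\ref{lem:flow} for $\xi_n$.

We first identify $g_n$. For $x\in P_0$,
\[
 \tau(xg_n)=(n+1)^{-1}(\tau\otimes\tau)\big(K^*\partial x\,(\partial s_n)^*\big),
\]
and the Leibniz rule gives
\[
 K^*\partial x=\partial(y^*xy)-\partial(y^*)\cdot xy-y^*x\cdot\partial y .
\]
By \eqref{eq:number}, the first term contributes $\tau(xz_n)$. The other two terms have $L^1$-norm at most $C_y\|x\|_1$, where $C_y$ depends only on $y$. Also $\|\partial s_n\|\le C(n+1)^{1/2}$. Duality between $L^1$ and $P''$ therefore gives
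\begin{equation}\label{eq:g}
 \|g_n-z_n\|\longrightarrow0.
\end{equation}

Next we compute $Vz_n$. Since $\|Vy\|\le2\|\partial y\|\|\xi_n\|\to0$ and $s_n$ is bounded,
\[
 Vz_n=y(Vs_n)y^*+o(1)=(KT_nT_n^*K^*)\#S+o(1).
\]
Put $K_0=y_0\otimes y_0^*$ and $\zeta_n=K_0(T_nT_n^*-\Lambda\otimes\Lambda)K_0^*$. By \eqref{eq:bounded},
\[
 \|KT_nT_n^*K^*-k^2\otimes k^2-\zeta_n\|\le C\varepsilon .
\]
By \eqref{eq:compress}, $\limsup\|\zeta_n\|\le C\tau(p)$. Moreover $\zeta_n=(p\otimes p)\zeta_n$, so Lemma~\ref{lem:gauss} gains a further factor $\tau(p)^{1/2}$. Thus
\begin{equation}\label{eq:Vz}
 \limsup_n\|Vz_n-k^2Sk^2\|\le C\varepsilon .
\end{equation}

Put $\Psi(t)=k'\alpha_t(S+\mathrm iz_n)k'$ for $0\le t\le\pi/2$. As $n\to\infty$, we have $\alpha_t(k)\to k$ uniformly in $t$, and $k'k^2=k'$. Since $\alpha_t$ is isometric, \eqref{eq:g} and \eqref{eq:Vz} give
$\|\Psi'(t)-\mathrm i\Psi(t)\|\le C\varepsilon$ for large $n$. Integrating $(e^{-\mathrm it}\Psi(t))'$ gives $\|\Psi(\pi/2)-\mathrm i\Psi(0)\|\le C\varepsilon$. Taking real parts, we obtain
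\[
 \|k'\alpha_{\pi/2}(S)k'+k'z_nk'\|\le C\varepsilon .
\]
For large $n$, the automorphism $\alpha_{\pi/2}$ is $\eta$-small.
\end{proof}

\subsection{Assembling the pieces}

We need two standard facts. The first is a change of Gaussian basis, similar to those in \cite[Section~8.1]{ELN}. The second belongs to Thiel's theory of diffuse traces \cite{Thiel}.

\begin{lemma}\label{lem:basis}
Let $z_1,\dots,z_N\in P$ satisfy $\sum z_iz_i^*=1$. Let $S$ and $S_{ij}$, $1\le i,j\le N$, be distinct generators of $D$. Put
\[
 G_{ii}=S_{ii},\qquad G_{ij}=G_{ji}^*=(S_{ij}+\mathrm iS_{ji})/\sqrt2\quad(i<j).
\]
There is a trace-preserving automorphism $\gamma$ of $P\fr D$, fixing $P$ and all other generators, with
$\gamma(S)=\sum_{i,j}z_iG_{ij}z_j^*$.
\end{lemma}
\begin{proof}
Put $K_{ij}=z_i\otimes z_j^*$, so that $K_{ij}^\dagger=K_{ji}$. The proposed image is $\sum\rho_{ij}\#S_{ij}$, where $\rho_{ii}=K_{ii}$ and, for $i<j$,
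\[
 \rho_{ij}=(K_{ij}+K_{ji})/\sqrt2,\qquad\rho_{ji}=\mathrm i(K_{ij}-K_{ji})/\sqrt2 .
\]
Regard $\rho=(\rho_{ij})$ as a row. Then $\rho\rho^*=\sum K_{ij}K_{ij}^*=1$, so
\[
 O=\begin{pmatrix}0&\rho\\ \rho^*&1-\rho^*\rho\end{pmatrix}
\]
is a self-adjoint unitary matrix. Its entries are fixed by $\dagger$.

For $\dagger$-fixed $\zeta,\zeta'$ and $x\in P$, the conditional expectation of $(\zeta\#S)x(\zeta'\#S)$ onto $P$ is $(\id\otimes\tau(\,\cdot\,x))(\zeta\zeta'^*)$. So applying $O$ to the column $(S,(S_{ij}))$ gives a $P$-valued semicircular family with unchanged covariance. By the Wick formula, the substitution preserves the trace. It is an involution, since $O^2=1$.
\end{proof}

\begin{lemma}\label{lem:diffuse}
If $P$ is simple, there is a positive $e\in P_\Lambda$ whose spectral distribution, restricted to $(0,\infty)$, is Lebesgue measure on an interval $(0,c]$ with $0<c\le1$.
\end{lemma}
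\begin{proof}
The algebra $P$ is infinite dimensional and simple, so $P''$ has no minimal projections. The strong closure of $P_\Lambda$ is a corner $qP''q$. For $\epsilon>0$, consider the self-adjoint elements of $P_\Lambda$ whose distribution in this corner has no atom of mass at least $\epsilon$. They form an open set, because the largest atom is upper semicontinuous under weak convergence.

This set is also dense. Indeed, any self-adjoint element acquires an atomless distribution after a small perturbation in $qP''q$. By Kaplansky's theorem, that perturbation is a strong limit of equally small self-adjoint elements of $P_\Lambda$. Baire's theorem now gives $x=x^*\in P_\Lambda$ with atomless distribution in the corner. Take $e=F(|x|)$, where $F(t)=\tau(1_{(0,t]}(|x|))$.
\end{proof}

\begin{theorem}\label{thm:absorption}
Suppose that $P=A\fr B$ is simple, with $A\ne\C$ and $\dim B\ge3$. For every $\eta>0$ there is a trace-preserving isomorphism $P\to P\fr D$ which fixes $B$ and acts on $A$ as $\Ad(U)$, with $\|U-1\|\le\eta$.
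\end{theorem}
\begin{proof}
\emph{Step 1: one generator.}
Let $S$ be a generator of $D$, and reserve an infinite set of other generators. Given $\varepsilon,\eta>0$, we construct an $\eta$-small automorphism $\alpha$ of $P\fr D$ with $\dist(\alpha(S),P)<\varepsilon$. It will fix all generators other than $S$ and the reserved ones.

Take $e,c$ from Lemma~\ref{lem:diffuse} and put $h=(e-c/2)_+$. By simplicity,
\[
 1=\sum_{l=1}^{l_0}x_lh^2x_l^*
\]
for some $x_l\in P$. For a large integer $q$, choose nonnegative continuous functions $\phi_1,\dots,\phi_q$ with $\sum\phi_\mu^2=1$ on $[c/2,c]$, each supported in a closed subinterval of $(0,\infty)$ of length at most $2/q$. List the $N=l_0q$ elements $x_lh\phi_\mu(e)$ as $z_1,\dots,z_N$. Then $\sum z_iz_i^*=1$. Let $\gamma$ be given by Lemma~\ref{lem:basis}, with the $S_{ij}$ among the reserved generators.

For each unordered pair $\{i,j\}$, choose nonzero positive contractions $k_{ij},k'_{ij}$, which are continuous functions of $e$ vanishing at zero, such that
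\[
 k_{ij}k'_{ij}=k'_{ij},\qquad z_ik'_{ij}=z_i,\qquad z_jk'_{ij}=z_j,\qquad\tau(\operatorname{supp}k_{ij})\le5/q .
\]
Apply Proposition~\ref{prop:corner} to each of the $N^2$ generators $S_{ij}$ in turn, extending by the identity on the other generators. At the step for $S_{ij}$, this moves $S_{ij}$ so that its compression by $k'_{ij}$ is within $Cq^{-3/2}$ of an element of $P$. Choose each later automorphism so small that it almost fixes this element and $k'_{ij}$. The earlier automorphisms fix $S_{ij}$, and the later ones are isometric. The composite $\beta$, with later automorphisms applied last, can thus be made arbitrarily small, and there are $y_{ij}\in P$ with
\[
 \|k'_{ij}\beta(G_{ij})k'_{ij}-y_{ij}\|\le Cq^{-3/2}\qquad(1\le i,j\le N).
\]
Here $C$ does not depend on $q$. If $\beta$ is small enough, then $\beta\gamma(S)$ is within $\varepsilon/2$ of
\[
 \sum_{i,j}z_i\,\beta(G_{ij})\,z_j^*=\sum_{i,j}z_i\,k'_{ij}\beta(G_{ij})k'_{ij}\,z_j^*.
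\]
The row $(z_i)$ has norm one, and an $N\times N$ matrix has norm at most $N$ times that of its largest entry. So the last sum differs from $\sum z_iy_{ij}z_j^*\in P$ by at most
\[
 N\cdot Cq^{-3/2}=Cl_0\,q^{-1/2}.
\]
Since $l_0$ does not depend on $q$, we may take $\alpha=\beta\gamma$ for large $q$.

\smallskip
\emph{Step 2: arbitrary elements.}
Given finitely many generators, reserve for them disjoint infinite sets of other generators. Apply Step~1 to each in turn, again making later automorphisms almost fix the elements of $P$ already obtained. This moves all the given generators close to $P$ by one arbitrarily small automorphism. Polynomial approximation then gives, for every $z\in P\fr D$ and $\varepsilon,\eta>0$, an $\eta$-small $\alpha$ with $\dist(\alpha(z),P)<\varepsilon$.

\smallskip
\emph{Step 3: intertwining.}
This is the automorphism approximation property of \cite[Proposition~1.2]{Shl}, and the conclusion follows by a one-sided Elliott intertwining. Let $(z_n)$ run through a countable dense subset of $P\fr D$, repeating each element infinitely often. Put $\gamma_0=\id$. Choose an $\eta_n$-small $\alpha_n$ and $y_n\in P$ with $\|\alpha_n\gamma_{n-1}^{-1}(z_n)-y_n\|<2^{-n}$, and put $\gamma_n=\gamma_{n-1}\alpha_n^{-1}$. Take $\eta_n\le2^{-n}\eta$ so small that $\alpha_n^{-1}$ moves $y_1,\dots,y_{n-1}$ by less than $2^{-n}$.

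The maps $\gamma_n$ fix $B$, and they act on $A$ by unitaries $U_n$ with $U_0=1$ and $\|U_n-U_{n-1}\|\le\eta_n$. So $\gamma_n|_P$ converges pointwise to a trace-preserving embedding $\Phi$ of the required form. Since $\|\Phi(y_n)-z_n\|\le2^{1-n}$, it is onto.
\end{proof}

\section{Simplicity}\label{sec:simple}

\subsection{Matrix summands}

Let $\pi$ be a representation of $A$ which factors through a finite-dimensional direct summand of $A''$. On the Hilbert--Schmidt operators of its space, with norm $\|\cdot\|_{\mathrm{HS}}$, put
\[
 \Theta_A(Z)=Z+\sum_{c\text{ a letter of }A}\pi(c)Z\pi(c)^*.
\]
As $\pi$ is a bounded map of finite rank on $L^2(A)$, the series converges in norm. It may be computed in any orthonormal basis of $L^2(A)$. Using the normalized matrix units $(n_j/\alpha_j)^{1/2}e^j_{kl}$, we get
\[
 \Theta_A=\sum_j\frac{n_j^2}{\alpha_j}\,\Pi_j,\qquad
 \Pi_j(Z)=\frac1{n_j}\sum_{k,l}\pi(e^j_{kl})Z\pi(e^j_{lk}).
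\]
The $\Pi_j$ are mutually orthogonal projections. Hence
\begin{equation}\label{eq:gap}
 \langle\Theta_AZ,Z\rangle\le\nu(A)\,\|\Theta_AZ\|_{\mathrm{HS}}^2 .
\end{equation}
If $\pi$ is irreducible and corresponds to the $j$th summand, then $\Theta_A(1)=(n_j^2/\alpha_j)1$.

The following inequality is contained in Ueda's description of free products of von Neumann algebras \cite{Ueda}. Its short proof is the model for the argument after it.

\begin{lemma}\label{lem:nu}
$\nu(A\fr B)\le\max\{0,\ \nu(A)+\nu(B)-1\}$.
\end{lemma}
\begin{proof}
Suppose that $\nu(P)>0$, and let $\pi$ be the irreducible representation of a summand attaining it. Let $X$ and $Y$ be the sums of $\pi(ww^*)$ over the words beginning in $A$ and in $B$, respectively. Then $W=1+X+Y$ equals $\nu(P)^{-1}1$, and
$W=\Theta_A(1+Y)=\Theta_B(1+X)$. By \eqref{eq:gap},
\[
 (1+\nu(P))\|W\|_{\mathrm{HS}}^2=\langle W,2+X+Y\rangle\le(\nu(A)+\nu(B))\|W\|_{\mathrm{HS}}^2 .\qedhere
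\]
\end{proof}

\subsection{The ideal generated by the covariance}

\begin{proposition}\label{prop:ideal}
Suppose that $\dim B\ge3$, and let $J$ be the closed ideal of $P$ generated by $\Lambda$.
\begin{enumerate}
\item If $J=P$, then $P$ is simple.
\item Every tracial state of $P$ restricts to a multiple of $\tau$ on $J$.
\item Let $\pi$ be a representation of $P$ vanishing on $J$. Then $\pi|_A$ and $\pi|_B$ factor through finite-dimensional direct summands of $A''$ and $B''$, and $\nu(A)+\nu(B)\ge1$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $J'$ be a nonzero closed ideal. If $\tau(\Lambda h)=0$ for all $h\in J'$, then $J'\Lambda=0$ by faithfulness, which contradicts $J=P$. Lemma~\ref{lem:average} therefore gives $\Lambda\in J'$, so $J'=P$.

(ii) Let $\sigma$ be a tracial state and $h\in P$. Let the length of $u$ tend to infinity through odd values in $\sigma(\E\,u^*hu)=\sigma(h\,\E\,uu^*)$. This gives $\sigma(\Lambda)\tau(h\Lambda)=\sigma(h\Lambda)$. By traciality, $\sigma=\sigma(\Lambda)\tau$ on $J$.

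(iii) Both $\Lambda_A$ and $\Lambda_B$ belong to $J$. Hence
\begin{equation}\label{eq:minus}
 \pi(xx')=-\pi(x\Lambda_B^\circ x')\qquad(x,x'\in P),
\end{equation}
and similarly with $\Lambda_A^\circ$. Let $F$ be the projection onto the span of the words beginning in $B$. Then $(1-F)\Lambda_B^\circ(1-F)=0$, and $\|xF\|\le\|x\|_2$ for $x\in A$. For positive $x\in A$, \eqref{eq:minus} gives
\[
 \|\pi(x)\|^2\le\|x\Lambda_B^\circ x\|\le2\|\Lambda_B^\circ\|\,\|x\|\,\|x\|_2 .
\]
Replacing $x$ by $\min\{x,\|\pi(x)\|\}$ preserves $\pi(x)$ and does not increase $\|x\|_2$. So $\|\pi(x)\|\le C\|x\|_2$. Passing to $|x|$ extends this to all $x\in A$.

Thus $\pi|_A$ extends normally to $A''$. In the summand on which the extension is faithful, the nonzero projections have trace bounded below, so that summand is finite dimensional. The same argument applies to $B$.

Now fix a finite set $\mathcal L$ of letters and a unit vector $\zeta$, and let $G$ be the projection onto $\C\zeta$. Let $u,v$ range over the words of length $k\ge1$ in $\mathcal L$ which end in $A$. For fixed $i$, the elements $u\lambda_i^Bv^*$ are mutually orthogonal and have $2$-norm $\|\lambda_i^B\|_2$, which decays exponentially in $i$. By \eqref{eq:minus} and Lemma~\ref{lem:RD}, for all scalars $c_{uv}$,
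\[
 \Big\|\sum_{u,v}c_{uv}\pi(uv^*)\Big\|
 \le\sum_i\Big\|\sum_{u,v}c_{uv}\,u\lambda_i^Bv^*\Big\|
 \le C_{\mathcal L}\,k^{3/2}\Big(\sum_{u,v}|c_{uv}|^2\Big)^{1/2}.
\]
It follows that
\[
 \Big\|\sum_u\pi(u^*)G\pi(u)\Big\|_{\mathrm{HS}}^2=\sum_{u,v}|\langle\pi(uv^*)\zeta,\zeta\rangle|^2\le C_{\mathcal L}^2k^3 .
\]
The same bound holds for words ending in $B$.

For $0<t<1$, we may therefore define positive Hilbert--Schmidt operators $X$ and $Y$ as the sums of $t^{|w|}\pi(w)G\pi(w)^*$ over the words in $\mathcal L$ which begin in $A$ and in $B$, respectively. Put $W=G+X+Y$. By positivity, any partial sum of $G,X,Y$ has Hilbert--Schmidt norm at most $\|W\|_{\mathrm{HS}}$. If $\Theta_A^{\mathcal L}$ denotes the series for $\Theta_A$ restricted to $\mathcal L$, then
\[
 \Theta_A^{\mathcal L}(G+Y)=W+(t^{-1}-1)X .
\]
Given $\epsilon>0$, choose $\mathcal L$ large and $t$ close to $1$, so that
\[
 \|\Theta_A(G+Y)-W\|_{\mathrm{HS}}\le\epsilon\|W\|_{\mathrm{HS}},\qquad
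 \|\Theta_B(G+X)-W\|_{\mathrm{HS}}\le\epsilon\|W\|_{\mathrm{HS}}.
\]
By \eqref{eq:gap},
\[
 \|W\|_{\mathrm{HS}}^2\le\langle W,G+Y\rangle+\langle W,G+X\rangle
 \le\big((\nu(A)+\nu(B))(1+\epsilon)^2+2\epsilon\big)\|W\|_{\mathrm{HS}}^2 .
\]
Since $W\ne0$ and $\epsilon$ is arbitrary, $\nu(A)+\nu(B)\ge1$.
\end{proof}

For the converse, we use the spectral radius argument of Cowling, Haagerup and Howe \cite{CHH}.

\begin{proposition}\label{prop:findim}
If $\mathcal A=(A_i)_i$ is proper and $\sum_i(1-\nu(A_i))\le1$, then $P_{\mathcal A}$ has a finite-dimensional representation.
\end{proposition}
\begin{proof}
Discard the scalar factors and put $\nu_i=\nu(A_i)$. Then $0<\nu_i<1$, and $\nu_i\ge\frac12$ with at most one exception. Choose a summand of $A_i''$ attaining $\nu_i$. All but at most one of these are one-dimensional. Together they define a finite-dimensional representation $\pi$ of the algebraic free product, in which the characters act by scalars.

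The sum of $\pi(cc^*)$ over the letters of $A_i$ is the scalar $\theta_i=\nu_i^{-1}-1$. For $0<t<1$, put $p_i=t\theta_i/(1+t\theta_i)$. Then $\sum_ip_i<\sum_i(1-\nu_i)\le1$. Let $\tr$ be the normalized trace. Grouping arbitrary sequences of indices into constant runs gives
\[
 \sum_wt^{|w|}\tr\pi(ww^*)=\sum_{k\ge0}\ \sum_{i_1\ne i_2\ne\dots\ne i_k}\ \prod_{l=1}^k\frac{p_{i_l}}{1-p_{i_l}}
 =\frac1{1-\sum_ip_i}<\infty .
\]
By the Cauchy--Schwarz inequality, $|\tr\pi(x)|\le C_t\,t^{-d/2}\|x\|_2$ whenever $x$ has length at most $d$. Apply this to $(x^*x)^m$, which has length at most $2md$, and take $2m$th roots. In the limit, $\|\pi(x)\|\le t^{-d/2}\|x\|$. Letting $t\to1$ shows that $\pi$ extends to $P_{\mathcal A}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absorb}]
Assume (i), and group the factors as $P_{\mathcal A}=A\fr B$ with $A,B\ne\C$. Applying Lemma~\ref{lem:nu} repeatedly shows that
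\[
 1-\nu(A)\ge\min\Big\{1,\sum(1-\nu(A_i))\Big\},
\]
where the sum is over any finite set of the factors in $A$. The same holds for $B$. Since $\nu(A),\nu(B)<1$, condition (i) gives $\nu(A)+\nu(B)<1$.

A two-dimensional algebra has $\nu\ge\frac12$, so one of $A,B$ has dimension at least three. Suppose it is $B$. By Proposition~\ref{prop:ideal}, $J=P$ and $P$ is simple. Theorem~\ref{thm:absorption} then gives (iv), with the last assertion of the theorem. In the other case, interchange the roles of $A$ and $B$ and compose the resulting isomorphism with $\Ad(U^*)$. Thus (i) implies (ii) and (iv).

The product is infinite dimensional, so (ii) implies (iii). Proposition~\ref{prop:findim} shows that (iii) implies (i). Finally, $P_{\mathcal A}\fr D$ is the product of a family satisfying (i). It is therefore simple, and (iv) implies (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regular}]
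Theorem~\ref{thm:absorb} gives trace-preserving isomorphisms $\Phi_n:P\to P\fr D$ converging pointwise to the inclusion. Their inverses define a trace-preserving embedding of $P\fr D$ into the norm ultrapower of $P$ which extends the diagonal map. Thus $P$ is selfless. A selfless algebra whose selected state is tracial has a unique tracial state, stable rank one and strict comparison \cite[Theorem~3.1]{Robert}.
\end{proof}

\section{Classification and its scope}\label{sec:class}

We use the following results of \cite[Theorem~1 and Proposition~2.5]{ELN}.

\begin{theorem}[Elliott--Li--Niu]\label{thm:ELN}
Let $\mathcal A,\mathcal B$ be nonempty families of nuclear UCT algebras.
\begin{enumerate}
\item Any unital morphism from $\Ell(P_{\mathcal A}\fr D)$ to $\Ell(P_{\mathcal B}\fr D)$ comes from a unital embedding, and any isomorphism comes from a $^*$-isomorphism.
\item The group $\mathrm K_1(P_{\mathcal A})$ is $\bigoplus_i\mathrm K_1(A_i)$, and $\mathrm K_0(P_{\mathcal A})$ is $\bigoplus_i\mathrm K_0(A_i)$ with the unit classes identified. Adjoining $D$ changes neither these groups nor the unit and the selected trace pairing. The algebra $P_{\mathcal A}\fr D$ has a unique trace, and its nonzero positive $\mathrm K_0$-classes are those of positive trace.
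\item Every monotracial Elliott invariant with countable $\mathrm K$-groups and this order is the invariant of $F\fr D$ for some simple nuclear UCT algebra $F$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Theorem~\ref{thm:absorb} gives isomorphisms $\Phi_{\mathcal A}:P_{\mathcal A}\to P_{\mathcal A}\fr D$ and $\Phi_{\mathcal B}:P_{\mathcal B}\to P_{\mathcal B}\fr D$. Given a unital morphism $\chi$ of Elliott invariants, realize $\Ell(\Phi_{\mathcal B})\,\chi\,\Ell(\Phi_{\mathcal A})^{-1}$ by a map $\Psi$ as in Theorem~\ref{thm:ELN}(i). Then $\Phi_{\mathcal B}^{-1}\Psi\Phi_{\mathcal A}$ realizes $\chi$. It can be chosen to be an isomorphism when $\chi$ is one.
\end{proof}

In particular, parts (ii) and (iii) of Theorem~\ref{thm:ELN} compute the invariant of each product in Theorem~\ref{thm:class} and describe the range.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
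For $n\ge2$, let $A$ be the dimension drop algebra of continuous functions $f:[0,1]\to\mathrm M_n\otimes\mathrm M_{n+1}$ with $f(0)\in\mathrm M_n\otimes1$ and $f(1)\in1\otimes\mathrm M_{n+1}$. Let $B=\mathrm C([0,1])$. Select the traces
\[
 \tfrac12\tr f(0)+\tfrac12\int_0^1\tr f(t)\,dt\quad\text{on }A,\qquad
 \Big(1-\frac1{2n^2}\Big)f(0)+\frac1{2n^2}\int_0^1f(t)\,dt\quad\text{on }B,
\]
and put $P_n=A\fr B$. The only matrix summand of $A''$ is $\mathrm M_n$, and the only one of $B''$ is $\C$. Moreover $\nu(A)+\nu(B)=1$, so $P_n$ is not simple.

By Proposition~\ref{prop:ideal}(i), the ideal $J$ is proper. By part (iii) of that proposition, every representation of $P_n/J$ maps $B$ to scalars and $A$ onto a copy of $\mathrm M_n$. Thus $P_n/J\cong\mathrm M_n$, and $J$ is infinite dimensional.

A tracial state is the sum of the canonical extension of its restriction to $J$ and a trace vanishing on $J$. By Proposition~\ref{prop:ideal}(ii), the trace simplex of $P_n$ is therefore a nondegenerate segment. Both factors have $\mathrm K_0=\Z[1]$ and $\mathrm K_1=0$ (see \cite{JS} for $A$), and so does $P_n$ by Theorem~\ref{thm:ELN}(ii). The order and the pairing are then forced. Hence $\Ell(P_n)$ does not depend on $n$.

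Let $\pi$ be a finite-dimensional representation of $P_n$. The restriction of $\tr\circ\pi$ to $J$ is a multiple of the faithful trace $\tau$, so $\pi|_J$ is zero or injective. It cannot be injective. Thus $\mathrm M_n$ is the only simple finite-dimensional quotient of $P_n$, and the $P_n$ are pairwise nonisomorphic.
\end{proof}

\begin{remark}[The other hypotheses]\label{rem:scope}
Properness cannot be dropped from Theorem~\ref{thm:class}: the Jiang--Su algebra is nuclear and has the same invariant as the nonnuclear algebra $D$. Nuclearity cannot be dropped either. For the CAR algebra $U$, the simple products $(D\otimes U)\fr D$ and $U\fr D$ have the same invariant and are not isomorphic \cite[Section~9]{ELN}.

Dropping the UCT would solve the UCT problem for every separable unital nuclear algebra $E$ with a faithful trace. Indeed, $E\fr\mathrm C^*(S_1,S_2)$ is simple, and it is $\mathrm{KK}$-equivalent to $E$ by contractibility of the intervals and the equivalence of full and reduced products \cite[Theorem~3.1]{FG}. By Corollary~\ref{cor:regular} and Theorem~\ref{thm:ELN}, it has the same invariant as $F\fr\mathrm C^*(S_1,S_2)$ for some UCT algebra $F$. An isomorphism would make $E$ and $F$ $\mathrm{KK}$-equivalent.

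We do not know whether a finer invariant classifies the nonsimple products, or the products of nuclear algebras without the UCT. Nontracial states are not treated here.
\end{remark}

\section{Examples and consequences}\label{sec:examples}

\begin{example}[Atomic measures]
Let $X,Y$ be contractible compact metrizable spaces, each with more than one point. Let $\mu,\mu'$ be probability measures of full support on them, with largest atoms of masses $\alpha,\beta\ge0$. Then
\[
 (\mathrm C(X),\mu)\fr(\mathrm C(Y),\mu')\cong D\quad\Longleftrightarrow\quad\alpha+\beta<1 .
\]
Indeed, the product has the pointed $\mathrm K$-groups of $\C$, and Theorems~\ref{thm:class} and~\ref{thm:absorb} apply. The measures may be purely atomic. When both have atoms, neither factor contains a Haar unitary or a nontrivial projection.
\end{example}

\begin{example}[Free products of amenable groups]
For a countable group $G$ with its canonical trace, $\nu(\mathrm C^*_{\mathrm r}(G))=1/|G|$, read as zero when $G$ is infinite. For amenable $G$, the group algebra is nuclear and satisfies the UCT \cite{Tu}. Theorem~\ref{thm:class} thus applies to the reduced algebra of every free product of two or more nontrivial countable amenable groups, other than $\Z/2*\Z/2$.

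For instance, let $G=\Z[1/2]\rtimes\Z$, where the generator acts by doubling. The Pimsner--Voiculescu sequence gives $\mathrm K_0(\mathrm C^*_{\mathrm r}(G))=\Z[1]$ and $\mathrm K_1(\mathrm C^*_{\mathrm r}(G))=\Z$, as for $\Z$. Hence
\[
 \mathrm C^*_{\mathrm r}(\Z/2*\Z)\cong\mathrm C^*_{\mathrm r}(\Z/2*G).
\]
Isomorphisms of this kind for free products of two infinite groups were obtained by Curda, Hua and Slutsky \cite{CHS}.
\end{example}

\end{document}
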